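\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\C}{\mathbb C}
\newcommand{\db}{\overline\partial}
\newcommand{\pd}{\partial}
\newcommand{\ov}{\overline}
\newcommand{\La}{\Lambda}
\newcommand{\var}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cM}{\mathcal M}
\newcommand{\cD}{\mathcal D}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}

\title[Sharp global Newlander--Nirenberg theorem]{Sharp global Newlander--Nirenberg theorem on $a_1$ domains with $C^2$ boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

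\begin{document}

\begin{abstract}
Let $M$ be a relatively compact $C^2$ domain in a complex manifold $\cM$ of dimension $n$, with $H^1(M,\Theta)=0$, whose Levi form has $n-1$ positive or at least two negative eigenvalues at each boundary point. We show that every formally integrable almost complex structure on $\ov M$ that is close to the given one in the Lipschitz norm is induced by an embedding of $\ov M$ into $\cM$. The embedding is of class $\La^{r+1/2}$ whenever the structure is of class $\La^r$, $r\geq1$. The gain $1/2$ cannot be increased, and closeness in the Zygmund norm $\La^1$ does not suffice. We also construct a $\db$ homotopy formula that gains $1/2$ derivative in every H\"older--Zygmund space on $a_q$ domains with $C^2$ boundary. These results answer both problems posed by Gong and Shi.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\cM$ be a complex manifold of dimension $n\geq2$ with holomorphic tangent bundle $\Theta$. Let $M=\{\rho<0\}\Subset\cM$, where $\rho\in C^2$ and $d\rho\neq0$ on $bM$. Our main result is the following.

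\begin{thm}\label{main}
Assume that $H^1(M,\Theta)=0$ and that the Levi form of $\rho$ has $n-1$ positive or at least two negative eigenvalues at each point of $bM$. Then there is $\delta>0$ with the following property. If a Lipschitz $\Theta$-valued $(0,1)$-form $A$ defines a formally integrable almost complex structure $H$ on $\ov M$ and $\|A\|_{\Lip(M)}<\delta$, then there is an embedding $F\colon\ov M\to\cM$ of class $\La^{3/2}$ with $F_*H=T^{0,1}\cM$ on $F(\ov M)$. Whenever $A\in\La^r(M)$ with $1\leq r<\infty$, the same $F$ belongs to $\La^{r+1/2}(M)$ and
\[
\|F-\mathrm{id}\|_{\La^{r+1/2}(M)}\leq C_r\|A\|_{\La^r(M)}.
\]
The constants $\delta$ and $C_r$ are stable under small $C^2$ perturbations of $\rho$.
\end{thm}

Here $\La^r$ is the H\"older--Zygmund space, the Lipschitz norm includes the sup norm, and $F-\mathrm{id}$ is measured in finitely many fixed charts. The structure defined by $A$ is $H=\{\xi+A\xi\colon\xi\in T^{0,1}\}$. In holomorphic coordinates it is spanned by
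\[
X_\alpha=\frac{\pd}{\pd\bar z^\alpha}+\sum_\beta A^\beta_{\bar\alpha}\frac{\pd}{\pd z^\beta},\qquad\alpha=1,\dots,n,
\]
and it is \emph{formally integrable} if $[X_\alpha,X_\beta]=0$ almost everywhere. The domain satisfies \emph{condition $a_q$} if its Levi form has at least $n-q$ positive or at least $q+1$ negative eigenvalues at each boundary point \cite{Ho}. The Levi hypothesis of Theorem~\ref{main} is thus $a_1$.

Hamilton \cite{Ha} constructed $F$ on $a_1$ domains when $bM$ and $A$ are $C^\infty$ and $A$ is small in a norm of high order. For strongly pseudoconvex $C^2$ domains in $\C^n$, Gan and Gong \cite{GG} obtained $F\in\La^{r-1}$ for $r>5$, and Shi \cite{Sh} obtained $F\in\La^{r+1/2-\ve}$ for $r>3/2$ and every $\ve>0$. Shi asked whether $\ve$ can be removed and whether $C^1$ structures can be allowed. The closest result to ours is that of Gong and Shi \cite{GS1}. They treat $C^2$ domains in manifolds, with $n-1$ positive or at least \emph{three} negative Levi eigenvalues. They assume that $A$ is small in $\La^{r_0}$ for some $r_0>5/2$ (with lower thresholds, all above $2$, in special cases), and they obtain $F\in\La^{r+1/2-\ve}$. Their second open problem asks for $F\in\La^{r+1/2}$. For the related local problem on integrability of connections, the exact gain was obtained by Gong \cite{Go2}.

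Theorem~\ref{main} gives the exact gain under Hamilton's Levi condition, and it applies as soon as $A$ is small in $C^1$, or in $\La^{r_0}$ for some $r_0>1$. Both exponents are optimal, and weak pseudoconvexity cannot be allowed.

\begin{thm}\label{sharp}
Let $\mathbb B$ be the unit ball of $\cM=\C^n$, $n\geq2$.
\begin{enumerate}
\item[(a)] For each $r\geq1$ there are formally integrable $A$ on $\ov{\mathbb B}$, arbitrarily small in $\Lip\cap\La^r$, for which no embedding $F$ as in Theorem~\ref{main} belongs to $\La^s(\mathbb B)$ with $s>r+1/2$.
\item[(b)] There are formally integrable $A\in C^\infty(\ov{\mathbb B})$, arbitrarily small in $\La^1$, such that $(\mathbb B,H)$ admits no holomorphic embedding into $\C^n$.
\item[(c)] On the convex domain $\{|z_2|^4+\sum_{\alpha\neq2}|z_\alpha|^2<1\}$, the conclusion of $\mathrm{(b)}$ holds with $A$ arbitrarily small in $C^\infty$.
\end{enumerate}
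\end{thm}

The proofs in \cite{Ha,GG,Sh,GS1} are of Nash--Moser type. In the last three the domain moves at each step, and its $C^2$ norm has to be controlled. We keep $M$ fixed and solve the Cauchy--Riemann equation for a map from $(M,H)$ to $\cM$. This equation is semilinear, so no derivatives are lost. What is needed is a parametrix for the Cauchy--Riemann complex of a Lipschitz structure. Its construction uses no support functions and treats convex and concave points together. For $A=0$ it gives the following.

\begin{thm}\label{hf}
Let $M$ have $C^2$ boundary and satisfy condition $a_q$, $1\leq q\leq n$. Let $V$ be a holomorphic vector bundle on $\cM$ with $H^q(M,\mathcal O(V))=0$. There are linear operators $P^0,Q^0$, independent of $s$ and bounded from $\La^s(M)$ to $\La^{s+1/2}(M)$ for every real $s$, such that
\[
\var=\db P^0\var+Q^0\db\var,\qquad\var\in\La^s_{(0,q)}(M,V).
\]
\end{thm}

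This answers the first open problem of \cite{GS1}. Gong and Shi \cite{GS2} proved such a formula on $\La^s$, $s>0$, when $bM\in\La^{s+3}$. Gong \cite{Go} had solved the $\db$ equation on $a_q$ domains, with additional boundary smoothness required for the $1/2$ gain in the concave case with $q>1$. For strongly pseudoconvex $C^2$ domains in $\C^n$ the theorem is due to Shi and Yao \cite{SY} for $s>0$ and to Yao \cite{Ya} for all $s$.

We also obtain a local theorem. It was proved in the $C^\infty$ category by Catlin \cite{Ca} and by Hanges and Jacobowitz \cite{HJ}, and for $r>3/2$, with a loss of $\ve$, by Shi \cite{Sh}.

\begin{cor}\label{local}
Let $H$ be a formally integrable almost complex structure of class $C^1\cap\La^r$, $r\geq1$, on one closed side of a $C^2$ hypersurface in $\mathbb R^{2n}$. If this side is strongly pseudoconvex with respect to $H$ at a point $p$, then there are $H$-holomorphic coordinates near $p$ that are of class $\La^{r+1/2}$ up to the boundary.
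\end{cor}

We make no claim about the local problem at concave boundary points.

\section{Outline of the paper}

Section~\ref{s:pre} collects facts on $\La^s$, a variant of Rychkov's one-sided reproducing formula \cite{Ry}, and commutator estimates of paradifferential type \cite{Bo}. Rychkov's construction was brought to the $\db$ problem in \cite{SY}, and one-sided smoothing is used in \cite{Sh,GS1}.

In Section~\ref{s:wt} we obtain an approximate homotopy formula on forms that may grow like a large power of $1/|\rho|$. We use H\"ormander's weighted inequality \cite{Ho} in a complete metric, as in \cite{AV,DF}, and pass to sup norms by Agmon's method \cite{Ag}. Pointwise bounds for $\db$ were derived from weighted $L^2$ estimates in a similar way by Christ \cite{Ch} and Delin \cite{De}. Only $\|A\|_{\Lip}$ and the second derivatives of $\rho$ enter here.

Section~\ref{s:loc} contains the main step. The part of a form at frequency $1/t$ is homotopic to a form concentrated in the layer $|\rho|\sim t$. On that layer the weight is essentially constant, so its large exponent does no harm, and the anisotropy of the metric produces a factor $t^{1/2}$. Summing over dyadic $t$ gives the parametrix.

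In Section~\ref{s:glob} we remove the compact error for $A=0$ by Riesz theory. This idea is used in \cite{GS2}, following Leiterer and Polyakov. Sections~\ref{s:step} and~\ref{s:conv} prove Theorem~\ref{main} and Corollary~\ref{local}; the integrability condition enters the iteration through a Bianchi identity, as in Kuranishi's method \cite{Ku}. Section~\ref{s:ex} proves Theorem~\ref{sharp}.

\section{Preliminaries}\label{s:pre}

\subsection{Notations}
Until the end of Section~\ref{s:conv}, $M$ satisfies condition $a_q$, and $A$ is formally integrable with $\|A\|_{\Lip}\leq\delta$. The number $\delta$ will be decreased finitely many times. Constants are independent of $A$ and of the scale $t\in(0,1]$. Those in Sections~\ref{s:pre}--\ref{s:loc} are also stable under small $C^2$ perturbations of $\rho$. We write $\|\cdot\|_0$ for the sup norm and $|\cdot|_s$ for the $\La^s$ norm.

On scalar $(0,k)$-forms put
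\[
D\sum_I\var_I\,d\bar z^I=\sum_{\alpha,I}X_\alpha\var_I\,d\bar z^\alpha\wedge d\bar z^I.
\]
Restriction to $H$ identifies $(0,k)$-forms with sections of $\bigwedge^kH^*$, and $D\var$ corresponds to $d\var|_H$. So $D$ is globally defined. Since $A$ is Lipschitz, $D\var$ is a distribution for $\var\in L^1_{loc}$, and the Leibniz rule holds for Lipschitz factors. Formal integrability gives $D^2\var=0$ for smooth $\var$, hence for $\var\in W^{1,1}_{loc}$.

Fix a Hermitian metric on $V$. Restricting the Chern connection to $H$ gives an operator $\cD$ on $V$-valued forms. In a holomorphic frame,
\[
\cD=D+\omega\wedge,\qquad\cD^2=(D\omega+\omega\wedge\omega)\wedge,
\]
where the matrix $\omega$ of $(0,1)$-forms is linear in $A$ with smooth coefficients. Thus $\cD^2$ is multiplication by a form bounded by $C\delta$, and $\cD=\db$ if $A=0$.

\subsection{Coordinate charts and norms}
For real $s$ let $\La^s(\C^n)=B^s_{\infty,\infty}(\C^n)$. On a domain, $\La^s$ is the space of restrictions with the quotient norm; on $M$ it is defined by charts. For $s>0$ this is the usual H\"older--Zygmund space. Stein's extension operator \cite{St} is bounded simultaneously on $L^\infty$, $\Lip$ and all $\La^s$, $s>0$.

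Cover $\ov M$ by finitely many coordinate balls $U$, with coordinates and a holomorphic frame of $V$ defined near $\ov U$, such that $M\cap U=\Omega\cap U$. Here either $\ov U\subset M$ and $\Omega=\C^n$, or $\Omega=\{x_{2n}>h(x')\}$ with $h$ a $1$-Lipschitz function on $\mathbb R^{2n-1}$. In each chart we extend the coefficients of $A$ from $M\cap U$ to $\C^n$ by Stein's operator and a cutoff. The extension need not be integrable.

Let $\cS$ be the Schwartz space and $\cS_0$ the subspace on which all moments vanish. Put $k_t(x)=t^{-2n}k(x/t)$ and $t_j=2^{-j}$, and abbreviate the dilate $k_{t_j}$ of a kernel to $k_j$. Let $k\in\cS_0$, and let $\mu\in\cS$ satisfy $\hat\mu=1+O(|\xi|^\infty)$. We use the following standard estimates on $\C^n$; see \cite{BCD,Ry}. For all real $s$,
\begin{equation}\label{P1}
\|k_t*f\|_0\leq Ct^s|f|_s,\qquad\Big|\sum_jk_j*f_j\Big|_s\leq C\sup_jt_j^{-s}\|f_j\|_0.
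\end{equation}
For $0<s'<s<l$ with $l$ an integer,
\begin{gather}
\Big|\sum_jf_j\Big|_s\leq C\sup_jt_j^{-s}\big(\|f_j\|_0+t_j^l\|\nabla^lf_j\|_0\big),\label{P2}\\
\|f-\mu_t*f\|_0+t^{s'}|f-\mu_t*f|_{s'}+t^l\|\nabla^l\mu_t*f\|_0\leq Ct^s|f|_s.\label{P3}
\end{gather}
For $s>0$ we also use interpolation, the product rule $|uv|_s\leq C(|u|_s\|v\|_0+\|u\|_0|v|_s)$, and the estimate $|\Phi(\cdot,u)|_s\leq C|u|_s$, valid for smooth $\Phi$ with $\Phi(\cdot,0)=0$ and $u$ with values in a fixed compact set.

\subsection{Smoothing operators}
Let $\Gamma=\{x_{2n}\geq|x'|+1\}$. Then $\Gamma+\Gamma\subset\Gamma$ and $2\Gamma\subset\Gamma$, and $\Omega+t\Gamma$ lies in $\Omega$ at distance at least $t/2$ from $b\Omega$. If $\supp k\subset-\Gamma$, then $k_t*f$ on $\Omega$ depends only on the restriction of $f$ to $\Omega+t\Gamma$.

There is a Schwartz function on $\mathbb R$ supported in $[1,\infty)$ with integral $1$ and vanishing higher moments \cite[Section~4]{Ry}. Taking a tensor product and changing variables linearly, we may assume from now on that $\supp\mu\subset-\Gamma$.

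\begin{lemma}\label{repr}
There are $\varpi\in\cS$ and $\theta,\psi,\psi',\phi\in\cS_0$, all supported in $-\Gamma$, such that for every tempered distribution $f$,
\[
f=\varpi*f+\sum_{j\geq1}\theta_j*\psi_j*\psi'_j*\phi_j*f.
\]
\end{lemma}
\begin{proof}
Let $\pi(a)=1-(1-a^4)^4$. Then
\[
\pi(a)-\pi(b)=(a-b)\prod_{l=1}^3\Big[(a-i^lb)\big((1-b^4)-i^l(1-a^4)\big)\Big].
\]
Each of the four factors vanishes at $(a,b)=(0,0)$ and at $(1,1)$. With $a=\hat\mu(\xi)$ and $b=\hat\mu(2\xi)$, they are therefore Fourier transforms of functions in $\cS_0$ supported in $-\Gamma$. Take $\hat\varpi=\pi(\hat\mu)$. The series telescopes.
\end{proof}

\begin{lemma}\label{comm}
Let $\|a\|_{\Lip(\C^n)}\leq1$, $k\in\cS_0$ and $r\geq1$. Let $\pd$ be a first-order partial derivative and $R_tf=a\,\pd(k_t*f)-k_t*(a\,\pd f)$. Then
\begin{align}
\|R_tf\|_0&\leq C\|f\|_0,\label{c1}\\
\|R_tf\|_0&\leq C_rt^{r-1/2}\big(|f|_{r-1/2}+|a|_r|f|_{1/2}\big),\label{c2}\\
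\Big|\sum_jR_{t_j}f_j\Big|_r&\leq C_r\Big(\sup_jt_j^{-r}\|f_j\|_0+|a|_r\sup_jt_j^{-5/4}\|f_j\|_0\Big).\label{c3}
\end{align}
\end{lemma}
\begin{proof}
The first estimate follows from
\begin{equation}\label{Rt}
R_tf(x)=\int(a(x)-a(y))(\pd k_t)(x-y)f(y)\,dy+k_t*(f\,\pd a)(x).
\end{equation}
Put $a^t=\mu_t*a$, $f^t=\mu_t*f$, $g=\pd f^t$ and $s=r-1/2$. Fix an integer $l>r$. By \eqref{c1} and \eqref{P3}, $\|R_t(f-f^t)\|_0\leq Ct^s|f|_s$. Next,
\[
R_tf^t(x)=\int k_t(x-y)(a(x)-a(y))g(y)\,dy.
\]
Since $\|g\|_0\leq Ct^{-1/2}|f|_{1/2}$, replacing $a$ by $a^t$ here costs at most $Ct^s|a|_r|f|_{1/2}$. As $k\in\cS_0$, we may then subtract from $(a^t(x)-a^t(y))g(y)$ its Taylor polynomial of degree $l-1$ at $y=x$. This bounds the integral by
\[
Ct^{l+1}\|\nabla^lg\|_0+Ct^l\sum_{i=1}^l\|\nabla^ia^t\|_0\|\nabla^{l-i}g\|_0.
\]
By interpolation the sum is at most $C(\|\nabla a^t\|_0\|\nabla^{l-1}g\|_0+\|\nabla^la^t\|_0\|g\|_0)$. Now \eqref{P3} gives \eqref{c2}.

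For \eqref{c3} put $a_j=a^{t_j}$ and $u_j=k_j*f_j$. Write $R_{t_j}f_j=w_j+(a-a_j)\pd u_j$, where $w_j$ is given by \eqref{Rt} with $a_j(x)$ in place of $a(x)$. We have $|a_j(x)-a(y)|\leq C(t_j+|x-y|)$ and $\|\nabla^ia_j\|_0\leq Ct_j^{1-i}$ for $i\geq1$. Hence $\|\nabla^iw_j\|_0\leq Ct_j^{-i}\|f_j\|_0$ for $i\geq0$, and \eqref{P2} bounds $\sum w_j$ by the first term in \eqref{c3}. Finally,
\[
\sum_j(a-a_j)\pd u_j=\sum_\nu(a_{\nu+1}-a_\nu)\sum_{j\leq\nu}\pd u_j.
\]
The derivatives of order $i$ of the two factors on the right are bounded by $Ct_\nu^{r-i}|a|_r$ and by $Ct_\nu^{-i}\sup_jt_j^{-5/4}\|f_j\|_0$, respectively. Apply \eqref{P2} again.
\end{proof}

\section{A weighted homotopy formula}\label{s:wt}

In this section forms are scalar, and $\sigma=-\rho$.

\subsection{A complete metric}
Fix a Hermitian metric on $\cM$. For $X=\xi+A\xi\in H$ put $|X|=|\xi|$ and
\[
|X|_g^2=\sigma^{-1}|X|^2+\sigma^{-2}|X\rho|^2.
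\]
Declaring $H$ orthogonal to $\ov H$ and conjugation isometric, we obtain a locally Lipschitz Riemannian metric $g$ on $M$.

Let $p\in bM$. Choose a smooth orthonormal frame $\xi_1,\dots,\xi_n$ of $T^{0,1}$ near $p$ whose first $n-1$ vectors at $p$ are tangent to $bM$ and diagonalize the Levi form, with eigenvalues $\lambda_1,\dots,\lambda_{n-1}$. Put $\xi_a'=\xi_a+A\xi_a$. Apply the Gram--Schmidt process for $|\cdot|$ to the fields $\xi'_a-(\xi'_a\rho/\xi'_n\rho)\xi'_n$, $a<n$, followed by $\xi'_n$. This gives a uniformly Lipschitz frame $L_1,\dots,L_n$ of $H$ with $L_a\rho=0$ for $a<n$. It is close to $(\xi_a(p))$ near $p$ when $\delta$ is small. The fields
\[
Z_a=\sigma^{1/2}L_a\quad(a<n),\qquad Z_n=\sigma(\sigma+|L_n\rho|^2)^{-1/2}L_n
\]
are $g$-orthonormal. We use finitely many such frames, together with Lipschitz $g$-orthonormal frames on a compact part of $M$. For a $(0,k)$-form $\eta$ we have
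\begin{equation}\label{aniso}
|\eta|_g\leq\sigma^{k/2}|\eta|,\qquad|D\rho\wedge\eta|\leq C\sigma^{-k/2}|\eta|_g.
\end{equation}
The second inequality holds because $D\rho\wedge\eta$ involves only the values of $\eta$ on $L_1,\dots,L_{n-1}$.

\begin{lemma}\label{geom}
For $x\in M$ define, in local coordinates,
\[
\Xi_x(w)=x+\sum_a\big(\bar w_aZ_a(x)+w_a\ov{Z_a}(x)\big),\qquad w\in\C^n.
\]
There are $c,C$, independent of $x$, such that on $\{|w|<c\}$ the function $\sigma\circ\Xi_x/\sigma(x)$ and the fields $\Xi_x^*Z_a$ are $C$-Lipschitz. Their values at $0$ are $1$ and $\pd/\pd\bar w_a$.
\end{lemma}
\begin{proof}
Only small $\tau=\sigma(x)$ needs discussion. The linear part $\ell$ of $\Xi_x$ satisfies $\|\ell\|\leq C\tau^{1/2}$, $\|\ell^{-1}\|\leq C\tau^{-1}$ and $|d\rho_x\circ\ell|\leq C\tau$. Since $\rho\in C^2$, the gradient of $\sigma\circ\Xi_x$ is $O(\tau)$. If $L$ is a uniformly Lipschitz field, then $\ell^{-1}\tau^{1/2}L\circ\Xi_x$ has Lipschitz constant at most $C\tau^{-1}\tau^{1/2}\tau^{1/2}=C$. The assertion follows from the formulas for $Z_a$.
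\end{proof}

Decrease $c$ so that $Cc$ is small. Let $O_x$ and $O'_x$ be the images of $\{|w|<c\}$ and $\{|w|<c/2\}$. In these charts $g$ is uniformly Lipschitz and uniformly comparable to the Euclidean metric. Hence $g$ is complete, and the divergences of the $Z_a$ and the coefficients of the brackets of the frame $(Z_a,\ov{Z_a})$ are bounded. A maximal net of small fixed mesh has bounded valence, so volumes of balls grow at most exponentially. We can therefore fix $\kappa\geq1$ such that
\begin{equation}\label{kappa}
|d\log\sigma|_g\leq\kappa,\qquad\sup_x\int_Me^{-2\kappa\dist(x,y)}\,dV(y)\leq C.
\end{equation}
In the rest of this section, distance, volume, adjoints and the $L^2$ norm $\|\cdot\|$ refer to $g$.

\subsection{The basic estimate}
Let $D_N=\sigma^ND\sigma^{-N}$.

\begin{lemma}\label{coer}
If $\delta$ is small, there are $N>1$ and $0\leq m\in C_0^\infty(M)$ such that
\[
\cQ(w):=\|D_Nw\|^2+\|D_N^*w\|^2+(mw,w)\geq16\kappa^2\|w\|^2
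\]
for all compactly supported $(0,q)$-forms $w$ of class $W^{1,2}$.
\end{lemma}
\begin{proof}
Constants in this proof are independent of $N$. Suppose first that $w$ is supported near $p\in bM$ and has smooth coefficients $w_J$ in the coframe dual to $(Z_a)$. Let $e_a$ be exterior multiplication by the $a$th covector, and $i_a=e_a^*$. With $\Phi=-\log\sigma$, let
\[
Y_a=Z_a+N(Z_a\Phi),\qquad Y'_a=-\ov{Z_a}+N(\ov{Z_a}\Phi)
\]
act on coefficients. By Cartan's formula and Lemma~\ref{geom}, the operators $Y_a^*-Y'_a$, $D_N-\sum e_aY_a$ and $D_N^*-\sum i_aY'_a$ are multiplications by uniformly bounded coefficients.

For sections $X,X'$ of $H$ put $\mathcal Hf(X,X')=X\ov{X'}f-\pi[X,\ov{X'}]f$, where $\pi$ is the projection onto $\ov H$ along $H$. This is tensorial in $X$ and $X'$. Write $[Z_a,\ov{Z_b}]=\sum(c^eZ_e+c'^e\ov{Z_e})$. A direct computation gives
\[
[Y_a,Y'_b]=2Nh_{ab}+\sum_e(c'^eY'_e-c^eY_e),\qquad h_{ab}=\mathcal H\Phi(Z_a,Z_b).
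\]
We have
\[
\mathcal H\Phi(X,X')=\sigma^{-1}\mathcal H\rho(X,X')+\sigma^{-2}X\rho\,\ov{X'\rho},
\]
and in the frame $(X_\alpha)$ the form $\mathcal H\rho$ differs from the complex Hessian of $\rho$ by $O(\delta)$. Put $\lambda_n=1$. Given $\ve>0$, we thus have $|h_{ab}-\lambda_a\delta_{ab}|\leq\ve$ almost everywhere, once $\delta$ and the neighborhood of $p$ are small.

Let $\mathcal Y^2=\sum(\|Y_aw\|^2+\|Y'_aw\|^2)$. Integration by parts and the identity $i_be_a+e_ai_b=\delta_{ab}$ give
\begin{align*}
\Big\|\sum e_aY_aw\Big\|^2+\Big\|\sum i_aY'_aw\Big\|^2&=\sum\|Y_aw\|^2+2N\sum(h_{ab}i_bw,i_aw)+O(\mathcal Y\|w\|),\\
\|Y_aw\|^2&=\|Y'_aw\|^2-2N(h_{aa}w,w)+O(\mathcal Y\|w\|).
\end{align*}
Apply the second identity to the fraction $1-\ve$ of $\|Y_aw\|^2$ if $\lambda_a<0$, and to the fraction $\ve$ otherwise. The left side of the first identity is then at least
\[
\ve\mathcal Y^2+2N\sum_{|J|=q}\Big(\sum_{a\in J}\lambda_a^++\sum_{a\notin J}\lambda_a^--C\ve\Big)\|w_J\|^2-C\mathcal Y\|w\|,
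\]
where $\lambda^\pm=\max(\pm\lambda,0)$. By condition $a_q$, at least $n-q+1$ of $\lambda_1,\dots,\lambda_n$ are positive or at least $q+1$ are negative. Each $J$ therefore contains a positive index or omits a negative one. Fixing $\ve$ small, we obtain
\[
\|D_Nw\|^2+\|D_N^*w\|^2\geq(cN-C)\|w\|^2.
\]
By density this holds for $W^{1,2}$ forms with the same support condition.

Choose smooth functions with $\sum_{k\geq0}\eta_k^2=1$ on $\ov M$, where $\eta_0\in C_0^\infty(M)$ and the others are supported in such neighborhoods. Their $g$-gradients are bounded. Apply the last inequality to $\eta_kw$, $k\geq1$, and take $m=N\eta_0^2$. This gives $\cQ(w)\geq(c'N-C')\|w\|^2$. Now take $N$ large.
\end{proof}

\subsection{Sup norm estimates}
Fix $N$, $m$ and an exponent $p>2n$. Put $\Box=D_ND_N^*+D_N^*D_N+m$ on $(0,q)$-forms, and consider the equation
\begin{equation}\label{box}
\Box w=D_Nf_-+f_0+D_N^*f_+,\qquad f=(f_-,f_0,f_+).
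\end{equation}
In the charts $\Xi_x$, the operator $D_N+D_N^*$ is a uniformly elliptic first-order system, and $\Box$ is a system in divergence form with positive scalar principal symbol. Their leading coefficients are uniformly Lipschitz and their other coefficients are uniformly bounded. The interior $L^p$ theory \cite[Chapter~6]{Mo}, with Friedrichs' lemma, gives
\begin{align}
\|v\|_{W^{1,p}(O'_x)}&\leq C\big(\|(D_N+D_N^*)v\|_{L^p(O_x)}+\|v\|_{L^p(O_x)}\big),\label{E1}\\
\|w\|_{W^{1,p}(O'_x)}&\leq C\big(\|f\|_{L^p(O_x)}+\|w\|_{L^2(O_x)}\big),\label{E2}
\end{align}
for any $v$ and any $W^{1,2}_{loc}$ solution $w$ of \eqref{box} for which the right sides are finite. Estimate \eqref{E1} also holds with $p=2$. Let $\mathcal L$ and $\mathcal W$ be the spaces of forms with finite norms $\sup_x\|\cdot\|_{L^p(O_x)}$ and $\sup_x\|\cdot\|_{W^{1,p}(O'_x)}$. Then $\mathcal W\subset L^\infty\subset\mathcal L$, where $L^\infty$ refers to $|\cdot|_g$.

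\begin{lemma}\label{green}
For $f\in\mathcal L$, equation \eqref{box} has a unique solution $w\in\mathcal L\cap W^{1,2}_{loc}$. It satisfies
\begin{equation}\label{agmon}
\|w\|_{W^{1,p}(O'_x)}\leq C\sup_ye^{-\kappa\dist(x,y)}\|f\|_{L^p(O_y)}.
\end{equation}
\end{lemma}
\begin{proof}
Let $w$ be such a solution. Put $\chi_0=e^{-2\kappa\dist(x,\cdot)}$ and $\chi=\max(\chi_0-\ve,0)$. Then $\chi$ has compact support, $|D\chi|_g\leq2\kappa\chi_0$, and $\chi_0w\in L^2$ by \eqref{kappa}. The Leibniz rule gives $\operatorname{Re}\cQ(w,\chi^2w)=\cQ(\chi w)-\||D\chi|_gw\|^2$. Testing \eqref{box} with $\chi^2w$, we get
\[
\cQ(\chi w)\leq4\kappa^2\|\chi_0w\|^2+C\|\chi_0f\|\big(\cQ(\chi w)^{1/2}+\|\chi_0w\|\big).
\]
By Lemma~\ref{coer}, $8\kappa^2\|\chi w\|^2\leq\frac12\cQ(\chi w)\leq5\kappa^2\|\chi_0w\|^2+C\|\chi_0f\|^2$. Letting $\ve\to0$ yields $\|\chi_0w\|\leq C\|\chi_0f\|$. With \eqref{kappa} and \eqref{E2} this proves \eqref{agmon}, and hence uniqueness.

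If $f$ has compact support, Lemma~\ref{coer} and the Lax--Milgram theorem give a solution with $w,D_Nw,D_N^*w\in L^2$. It lies in $W^{1,2}_{loc}$ by \eqref{E1} and in $\mathcal L$ by \eqref{E2}. For general $f$, truncate $f$. By \eqref{agmon} the corresponding solutions are bounded in $\mathcal W$ and converge locally.
\end{proof}

Write $[\var]_\nu=\sup_M\sigma^\nu|\var|_g$.

\begin{prop}\label{wt}
There are linear operators $\hat P,\hat Q,\hat K$ with
\[
[\hat P\var]_N+[\hat K\var]_{N-1}\leq C[\var]_N,\qquad[\hat Q\eta]_N\leq C[\eta]_N,
\]
such that $\var=D\hat P\var+\hat QD\var+\hat K\var$ for every $(0,q)$-form $\var$ with $[\var]_N+[D\var]_N<\infty$.
\end{prop}
\begin{proof}
After conjugating by $\sigma^N$, we work with $D_N$ and bounded forms. Let $G=\Box^{-1}$ be given by Lemma~\ref{green}. For $\var\in L^\infty$ put
\[
w=G\var,\qquad u=D_N^*w,\qquad v=D_Nw,\qquad\beta=D_N^*v.
\]
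Both $D_N^2$ and, by duality, $(D_N^*)^2$ vanish on $W^{1,2}_{loc}$. So $(D_N+D_N^*)(u+v)=\var-mw$. By \eqref{agmon} and \eqref{E1}, the norms of $w,u,v$ in $\mathcal W$, and hence that of $\beta$ in $\mathcal L$, are at most $C\|\var\|_{L^\infty}$.

We have $\beta=\var-D_Nu-mw$. If $D_N\var\in L^\infty$, then $D_N\beta=D_N\var-D_N(mw)$ and $D_N^*\beta=0$. Hence $\beta\in W^{1,2}_{loc}$ and
\[
\Box\beta=D_N^*D_N\var-D_N^*D_N(mw)+m\beta.
\]
By uniqueness, the formula holds with
\[
\hat P\var=u,\qquad\hat Q=GD_N^*,\qquad\hat K\var=mw+G\big(m\beta-D_N^*D_N(mw)\big).
\]
The data $m\beta$ and $D_N(mw)$ lie in $\mathcal L$ and are supported in $\supp m$. Since $e^{-\kappa\dist(x,y)}\leq\sigma(x)/\sigma(y)$ by \eqref{kappa}, estimate \eqref{agmon} gives $|\hat K\var|_g\leq C\sigma\|\var\|_{L^\infty}$.
\end{proof}

\section{Local homotopy formulas}\label{s:loc}

We return to the fixed metric of $\cM$ and to Lebesgue measure in coordinates.

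\subsection{A homotopy formula at one scale}
Fix a chart $U$ and $\zeta\in C_0^\infty(U)$. With the kernels of Lemma~\ref{repr}, define on scalar forms on $M$
\[
\Psi f=\zeta\,\psi_t*(\zeta f),\qquad\Psi'f=\zeta\,\psi'_t*(\zeta f).
\]

\begin{lemma}\label{scale}
For $0<t\leq1$ there are linear operators $P_t,Q_t,K_t$, of norm at most $Ct^{1/2}$ in the sup norm, such that
\[
\Psi\Psi'f=DP_tf+Q_tDf+K_tf\quad\text{on }M
\]
for every $(0,q)$-form $f$ with $f$ and $Df$ bounded. They depend only on values in $U$, and their values are supported in $\supp\zeta$.
\end{lemma}
\begin{proof}
\emph{Step 1: an interior parametrix.} Let $D_a$ be the operator $D$ with $A$ replaced by a small constant matrix $a$. Its symbol is exterior multiplication by a covector $s(a,\xi)$, linear in $\xi$, with $|s(a,\xi)|\geq c|\xi|$. Let $\iota(a,\xi)$ be the adjoint of this multiplication, and define $b(a,\cdot)$ by
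\[
\hat b(a,\xi)=\hat\psi(\xi)|s(a,\xi)|^{-2}\iota(a,\xi).
\]
Since $\hat\psi$ vanishes to infinite order at $0$, $b(a,\cdot)$ is a Schwartz function, depending smoothly on $a$. The kernel $b^t(a,x)=t^{1-2n}b(a,x/t)$ satisfies $D_a(b^t*f)+b^t*D_af=\psi_t*f$. Put
\[
Bf(x)=\zeta(x)\int b^t(A(x),x-y)\zeta(y)f(y)\,dy.
\]
For $f$ with compact support in $M$ and $f,Df\in L^1$, we get
\begin{equation}\label{DB}
DBf+BDf=\Psi f+Ef,
\end{equation}
where the kernels of $B$ and $E$ are bounded by
\begin{equation}\label{ker}
C_l\,t^{1-2n}(1+|x-y|/t)^{-l}\quad\text{for every }l.
\end{equation}
Indeed, $E$ consists of the terms in which a derivative falls on $\zeta$ or on $A(x)$, and of terms with kernels $\pd_y[b^t(A(x),x-y)(A(y)-A(x))]$, up to factors $\zeta$. All of these satisfy \eqref{ker} because $A$ is Lipschitz. In particular $B$ and $E$ have norm $O(t)$ in the sup norm.

\emph{Step 2: reduction to a boundary layer.} Choose $c_0>0$ so that $\sigma>3c_0t$ on $(\Omega+t\Gamma)\cap U$. Let $\chi$ be a smooth function of $\sigma/(c_0t)$ that equals $0$ for $\sigma\leq c_0t$ and $1$ for $\sigma\geq2c_0t$. As $\supp\psi\subset-\Gamma$, we have $\Psi(\chi f)=\Psi f$ and $\Psi(D\chi\wedge f)=0$ on $M$. Put
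\[
Tf=B(\chi f),\qquad Lf=B(D\chi\wedge f),\qquad Rf=E(D\chi\wedge f).
\]
Apply \eqref{DB} to $\chi f$ and to $D\chi\wedge f$. Since $D^2\chi=0$, we obtain
\begin{equation}\label{TL}
\Psi=DT+TD+L-E\chi,\qquad DL=LD+R
\end{equation}
on forms $f$ with $f,Df\in L^1_{loc}(M)$. Let $T',L',R',E'$ be the corresponding operators for $\psi'$.

The form $D\chi\wedge f$ is supported where $c_0t\leq\sigma\leq2c_0t$, and it is bounded by $Ct^{-1}|D\rho\wedge f|$. By \eqref{ker},
\[
|Lf|+|Rf|\leq C_l(1+\sigma/t)^{-l}\sup_{c_0t\leq\sigma\leq2c_0t}|D\rho\wedge f|,
\]
and likewise for $L',R'$. For a $(0,k)$-form $f$, the two inequalities \eqref{aniso} now give
\begin{gather}
[L'f]_N\leq Ct^{N+k/2}\|f\|_0,\qquad[R'f]_N\leq Ct^{N+(k+1)/2}\|f\|_0,\label{in}\\
\|Lf\|_0+\|Rf\|_0\leq Ct^{-\nu-k/2}[f]_\nu,\qquad\nu=N-1,\ N.\label{out}
\end{gather}
Also $L$ and $R$ are uniformly bounded in the sup norm.

\emph{Step 3: the formula.} By \eqref{TL},
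\begin{align*}
\Psi\Psi'&=DT\Psi'+T\Psi'D+T[D,\Psi']-E\chi\Psi'+L\Psi',\\
L\Psi'&=DLT'+LT'D-RT'-LE'\chi+LL'.
\end{align*}
By \eqref{in}, Proposition~\ref{wt} applies to $L'f$, whose derivative is $L'Df+R'f$. Hence
\[
LL'=DL\hat PL'+L\hat QL'D-R\hat PL'+L\hat QR'+L\hat KL'.
\]
So the formula holds with
\begin{gather*}
P_t=T\Psi'+LT'+L\hat PL',\qquad Q_t=T\Psi'+LT'+L\hat QL',\\
K_t=T[D,\Psi']-E\chi\Psi'-RT'-LE'\chi-R\hat PL'+L\hat QR'+L\hat KL'.
\end{gather*}
The commutator $[D,\Psi']$ is uniformly bounded by \eqref{c1}. Thus the terms without $\hat P,\hat Q,\hat K$ have norm $O(t)$. For the others use \eqref{in}, Proposition~\ref{wt} and \eqref{out}. The operators $L\hat PL'$ and $R\hat PL'$ have norm at most $Ct^{-N-(q-1)/2}t^{N+q/2}=Ct^{1/2}$. The operators $L\hat QL'$ and $L\hat QR'$ have norm at most $Ct^{-N-q/2}t^{N+(q+1)/2}=Ct^{1/2}$. Finally $L\hat KL'$ has norm $O(t)$.
\end{proof}

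\subsection{Estimates of homotopy operators}
We say that an operator has \emph{order $\nu$} if it is defined on $\bigcup_s\La^s$ and bounded from $\La^s$ to $\La^{s-\nu}$ for every real $s$.

\begin{prop}\label{param}
There are operators $P,Q$ of order $-1/2$, acting on $V$-valued $(0,q)$- and $(0,q+1)$-forms on $M$, such that $K=I-\cD P-Q\cD$ satisfies
\begin{equation}\label{K}
|K\var|_r\leq C_r\big(|\var|_{r-1/2}+|A|_r|\var|_{3/4}\big),\qquad r\geq1,
\end{equation}
for $\var\in\La^{3/4}\cap\La^{r-1/2}$. If $A=0$, then $K$ has order $-1/2$.
\end{prop}
\begin{proof}
First let $\var$ be a scalar form supported in a fixed compact subset of the interior of $\{\zeta=1\}$. We regard it as a form on $\Omega$, and we extend it to $\C^n$ with support in a slightly larger such set. Put $f_j=\phi_j*\var$, $u_j=P_{t_j}f_j$, and
\[
P_U\var=\sum_{j\geq1}\theta_j*u_j,\qquad Q_U\eta=\sum_{j\geq1}\theta_j*Q_{t_j}(\phi_j*\eta),
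\]
where bounded forms on $\Omega$ are extended by zero. On $\Omega$ these expressions do not depend on the extensions. By \eqref{P1} and Lemma~\ref{scale},
\begin{equation}\label{uj}
\|u_j\|_0+\|K_{t_j}f_j\|_0\leq C_st_j^{s+1/2}|\var|_s,\qquad s\in\mathbb R,
\end{equation}
and $P_U,Q_U$ have order $-1/2$.

Let $e_j=\psi_j*\psi'_j*f_j-\Psi\Psi'f_j$ on $\Omega$, with $t=t_j$. The kernels are Schwartz functions and $\var$ is supported away from $\supp(1-\zeta)$, so $\|e_j\|_0\leq C_{s,l}t_j^l|\var|_s$ for all $s$ and $l$. Lemmas~\ref{repr} and~\ref{scale} give $\var=DP_U\var+Q_UD\var+K_U\var$ on $\Omega$, where
\[
K_U\var=\varpi*\var+\sum_j\theta_j*\big(e_j+K_{t_j}f_j+Q_{t_j}[D,\phi_j*]\var\big)-\sum_j[D,\theta_j*]u_j.
\]
If $A=0$, the commutators vanish and $K_U$ has order $-1/2$. In general, the first sum satisfies \eqref{K} by \eqref{P1}, \eqref{uj} and \eqref{c2}. The second sum satisfies \eqref{K} by \eqref{c3} and \eqref{uj} with $s=r-1/2$ and $s=3/4$.

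Now take a partition of unity $\{\gamma_U\}$ on a neighborhood of $\ov M$, with $\zeta_U=1$ near $\supp\gamma_U$. Acting componentwise in holomorphic frames, set
\[
P\var=\sum_U\zeta_UP_U(\gamma_U\var),\qquad Q\eta=\sum_U\zeta_UQ_U(\gamma_U\eta).
\]
Then
\[
K=\sum_U\Big(\zeta_UK_U\gamma_U+\zeta_UQ_U(D\gamma_U-\gamma_U\cD)+(\zeta_UD-\cD\zeta_U)P_U\gamma_U\Big),
\]
where $\gamma_U$ and $\zeta_U$ stand for multiplication operators. The two operators in the inner parentheses are multiplications by matrices that are affine in $A$ with smooth coefficients. The product rule finishes the proof.
\end{proof}

\section{Globalizing the homotopy formula}\label{s:glob}

We use one known result on $\db$; see \cite[Theorem~3.4.6]{Ho}, and \cite[Appendix~B]{Go} for vector bundles and $C^2$ boundaries.

\smallskip
\noindent$(*)$ \emph{On an $a_q$ domain $M$ with $C^2$ boundary, a $V$-valued $(0,q)$-form in $L^2(M)$ that lies in $\db L^2_{loc}(M)$ lies in $\db L^2(M)$.}

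\begin{proof}[Proof of Theorem~\ref{hf}]
Take $A=0$ in Proposition~\ref{param}, so that $\db P+Q\db=I-K$. The operator $K$ is compact on each $\La^s$, and its generalized eigenvectors for nonzero eigenvalues belong to $C^\infty(\ov M)$. Its spectrum is therefore independent of $s$, and its resolvents on the various $\La^s$ are compatible. Let $\Pi$ be the Riesz projection at $1$. Its range $\cN\subset C^\infty(\ov M)$ is finite dimensional. The operator $R=(I-K+\Pi)^{-1}$ has order $0$ and preserves $\cN$, and $R-I=R(K-\Pi)$ has order $-1/2$.

The $\db$-closed forms constitute a closed $K$-invariant subspace of $\La^s$. By the Fredholm alternative on this subspace, the resolvents of $K$ preserve it, and hence so do $\Pi$ and $R$. Thus
\begin{equation}\label{closed}
\var=\db PR\var+\Pi R\var\qquad\text{if }\db\var=0.
\end{equation}

Let $\cN_0=\cN\cap\ker\db$. We claim that $\cN_0\subset\db C^\infty(\ov M)$. Let $\var\in\cN_0$. By the Dolbeault isomorphism and $(*)$, $\var=\db u$ with $u\in L^2(M)\subset\La^{-n}(M)$. Choose $u_\nu\in C_0^\infty(M)$ converging to $u$ in $L^2$. By \eqref{closed}, $\Pi R\db u_\nu$ belongs to the finite-dimensional space $\cN\cap\db C^\infty(\ov M)$. So does its limit $\Pi R\var=R\var$. Since $R$ maps $\cN_0$ onto itself, the claim follows.

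Choose a linear map $S\colon\cN\to C^\infty(\ov M)$ with $\db S=I$ on $\cN_0$. Then $T=PR+S\Pi R$ has order $-1/2$, and $\db T\var=\var$ for closed $\var$.

Write $\cN=\cN_0\oplus\cN_1$ and, accordingly, $R\Pi=\Pi_0+\Pi_1$. We have
\[
I=R\db P+RQ\db+\Pi_0+\Pi_1.
\]
Applying $\db$ gives $\db\Pi_1=(I-\db RQ)\db$. Since $\db$ is injective on $\cN_1$, there is an operator $\ell$ with values in $\cN_1$, given by pairing with finitely many test forms, such that $\ell\db=I$ on $\cN_1$. Put
\[
Q^0=RQ+\ell(I-\db RQ),\qquad J=(R-I)\db P+\Pi_0.
\]
Then $Q^0$ has order $-1/2$ and $I=\db P+J+Q^0\db$. The operator $J$ has order $0$ and its values are closed. So $P^0=P+TJ$ has the required properties.
\end{proof}

\section{Estimates for the inductive step}\label{s:step}

From now on $q=1$ and $V=\Theta$. To obtain the stability of the constants, we denote the domain of Theorem~\ref{main} by $M_0=\{\rho_0<0\}$ and work on any $M=\{\rho<0\}$ with $\|\rho-\rho_0\|_{C^2}\leq\delta$. Norms are taken on $M$ unless indicated otherwise.

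\subsection{The linear equation}

\begin{prop}\label{lin}
If $\delta$ is small, there is a linear operator $T$ such that for $\var,\cD\var\in\La^{3/4}$ and $r\geq1$,
\begin{align}
|T\var|_{s+1/2}&\leq C_s\big(|\var|_s+|\var|_{3/4}\big),\qquad s>0,\label{T1}\\
|\var-\cD T\var|_{3/4}&\leq\tfrac14|\var|_{3/4}+C|\cD\var|_{3/4},\label{T2}\\
|\var-\cD T\var|_r&\leq C_r\big(|\cD\var|_{r-1/2}+|\var|_{r-1/2}+(1+|A|_r)|\var|_{3/4}\big).\label{T3}
\end{align}
\end{prop}
\begin{proof}
Let $P,Q,K$ be given by Proposition~\ref{param} on $M$, and $P^0,Q^0$ by Theorem~\ref{hf} on $M_0$. Let $\mathcal E,\mathcal E_0$ be Stein extension operators for $M,M_0$. Put $\eta=\mathcal EK\var$. By \eqref{K} with $r=1$, $|\eta|_{\cM,1}\leq C|\var|_{3/4}$. For a small $\tau>0$ put
\[
S\eta=\sum_U\zeta_U\,\mu_\tau*(\gamma_U\eta).
\]
The commutator $[\db,S]\eta$ equals $\sum\big(\db\zeta_U\wedge\mu_\tau*(\gamma_U\eta)+\zeta_U\,\mu_\tau*(\db\gamma_U\wedge\eta)\big)$. This would vanish near $\ov M\cup\ov{M_0}$ if $\mu_\tau*$ were the identity. Hence \eqref{P3} gives
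\begin{equation}\label{S}
|\eta-S\eta|_{3/4}+|[\db,S]\eta|_{M_0,3/4}\leq C\tau^{1/4}|\var|_{3/4}.
\end{equation}
Define
\[
T\var=P\var+u,\qquad u=\mathcal E_0P^0(S\eta|_{M_0}),\qquad\beta=S\eta-\db u.
\]
Every $\La^s(\cM)$ norm of $u$ and of $\beta$ is at most $C_{s,\tau}|\var|_{3/4}$. Once $\tau$ is fixed, \eqref{T1} and \eqref{T3} follow from this, from Proposition~\ref{param}, and from
\[
\var-\cD T\var=Q\cD\var+K\var-\cD u.
\]

To prove \eqref{T2}, write
\[
\var-\cD T\var=Q\cD\var+(\eta-S\eta)+\beta-(\cD-\db)u.
\]
The last term has $\La^{3/4}$ norm at most $C_\tau\delta|\var|_{3/4}$. It remains to estimate $\beta$. On $M$ we have $\cD\eta=\cD\var-\cD^2P\var-\cD Q\cD\var$. The operators $\cD$ and $\cD-\db$ map $L^\infty$ into $\La^{-1}$ with norms at most $C$ and $C\delta$. So
\[
|\db\eta|_{-1}\leq C\big(|\cD\var|_{3/4}+\delta|\var|_{3/4}\big).
\]
If $\delta\leq c\tau$, then $S\db\eta$ on $M_0$ depends only on $\db\eta|_M$, because $\supp\mu\subset-\Gamma$. Therefore $|S\db\eta|_{M_0,3/4}\leq C_\tau|\db\eta|_{-1}$. On $M_0$ we have $\beta=Q^0\db S\eta$, and with \eqref{S} we get
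\[
|\beta|_{M_0,3/4}\leq(C\tau^{1/4}+C_\tau\delta)|\var|_{3/4}+C_\tau|\cD\var|_{3/4}.
\]
The form $\beta-\mathcal E_0(\beta|_{M_0})$ vanishes on $M_0$ and has Lipschitz norm at most $C_\tau|\var|_{3/4}$. Since $M$ lies within distance $C\delta$ of $M_0$, the $\La^{3/4}(M)$ norm of this form is at most $C_\tau\delta^{1/4}|\var|_{3/4}$. Altogether,
\[
|\var-\cD T\var|_{3/4}\leq(C\tau^{1/4}+C_\tau\delta^{1/4})|\var|_{3/4}+C_\tau|\cD\var|_{3/4}.
\]
Choose first $\tau$ and then $\delta$.
\end{proof}

\subsection{The nonlinear equation}
Let $z_U$ be the coordinate map of $U$. For $x$ near $\ov{M_0}$ and $y$ near $x$, the map
\[
y\mapsto\sum_U\gamma_U(x)\,(dz_U|_x)^{-1}\big(z_U(y)-z_U(x)\big)\in\Theta_x
\]
is holomorphic, with differential the identity at $y=x$. Its inverse $E(x,v)$ is smooth, and it is holomorphic in $v\in\Theta_x$ for small $v$. In coordinates, $E(z,v)=z+v+O(|v|^2)$.

We look for $F(x)=E(x,v(x))$, where $v$ is a small $C^1$ section of $\Theta$ on $\ov M$. In coordinates define
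\[
\cF(v)=E_v^{-1}DF=Dv+\Lambda(z,v),\qquad\Lambda(z,v)=E_v^{-1}D_zE,
\]
where $E_v$ is the Jacobian in $v$ and $D_z$ acts on the first variable. Then $\cF(v)$ is a global $\Theta$-valued $(0,1)$-form and $\cF(0)=A$. Moreover $\cF(v)=0$ if and only if $dF(H)\subset T^{0,1}\cM$. Write
\[
\cF(v)=\cD v+\cG(\cdot,v),\qquad\cG(z,v)=\Lambda(z,v)-\omega v.
\]
The function $\cG$ is smooth in $(z,v,A(z))$ and holomorphic in $v$. It is $O(|v|^2)$ when $A=0$, since $\db_zE=O(|v|^2)$. Hence, for small $\|v\|_0$,
\begin{equation}\label{Gv}
|\cG_v(\cdot,v)|_s\leq C_s\big(|A|_s+|v|_s\big),\qquad s>0.
\end{equation}

\begin{lemma}\label{bianchi}
We have $\cD\cF(v)=-\sum_\gamma\cG_{v^\gamma}(\cdot,v)\wedge\cF(v)^\gamma$.
\end{lemma}
\begin{proof}
Write $\cF=\cF(v)$. Differentiating $D_zE=E_v\Lambda$ in $v^\gamma$ gives $D_zE_{v^\gamma}=\sum_\beta E_{v^\beta v^\gamma}\Lambda^\beta+E_v\Lambda_{v^\gamma}$. Since $F\in C^1$, we have $D(E_v\cF)=D^2F=0$. Thus
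\[
0=E_vD\cF+\sum_{\beta,\gamma}E_{v^\beta v^\gamma}(Dv^\beta+\Lambda^\beta)\wedge\cF^\gamma+E_v\sum_\gamma\Lambda_{v^\gamma}\wedge\cF^\gamma.
\]
The middle sum is $\sum E_{v^\beta v^\gamma}\cF^\beta\wedge\cF^\gamma=0$. Multiply by $E_v^{-1}$ and use $\cD\cF=D\cF+\omega\wedge\cF$.
\end{proof}

\section{The convergence of iteration}\label{s:conv}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $v_0=0$, $\var_j=\cF(v_j)$ and $v_{j+1}=v_j-T\var_j$. Then $\var_0=A$ and
\begin{equation}\label{iter}
\var_{j+1}=(\var_j-\cD T\var_j)-\int_0^1\cG_v(\cdot,v_j-\lambda T\var_j)\,T\var_j\,d\lambda.
\end{equation}
Let $\ve_j=|\var_j|_{3/4}$, and suppose that $\ve_i\leq2^{-i}|A|_{3/4}$ for $i\leq j$. By \eqref{T1}, $|v_i|_{5/4}\leq C\delta$ for $i\leq j+1$, with $C$ independent of $j$. By \eqref{Gv} and Lemma~\ref{bianchi}, both $\cD\var_j$ and the integral in \eqref{iter} have $\La^{3/4}$ norm at most $C\delta\ve_j$. Now \eqref{T2} gives
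\[
\ve_{j+1}\leq(\tfrac14+C\delta)\ve_j\leq\tfrac12\ve_j
\]
if $\delta$ is small. This fixes $\delta$. The sequence $v_j$ converges in $\La^{5/4}$ to a section $v$ with $\cF(v)=0$ and $|v|_{5/4}\leq C\delta$. The map $F=E(\cdot,v)$ is $C^1$ close to the inclusion of $\ov M$, so it is an embedding, and $F_*H=T^{0,1}\cM$.

Let $A\in\La^r$ with $r\geq1$; this always holds for $r=1$. Put $a_j=|\var_j|_r$ and $\Sigma_j=a_0+\dots+a_j$. Then $|A|_r\leq\Sigma_j$, and $|v_i|_{r+1/2}\leq C_r\Sigma_j$ for $i\leq j+1$ by \eqref{T1}. By Lemma~\ref{bianchi}, \eqref{Gv}, \eqref{T1} and the product rule, the $\La^{r-1/2}$ norm of $\cD\var_j$ and the $\La^r$ norm of the integral in \eqref{iter} are at most
\[
C_r\big(|\var_j|_{r-1/2}+(1+\Sigma_j)\ve_j\big).
\]
By \eqref{T3}, $a_{j+1}$ satisfies a bound of the same form; in particular all $a_j$ are finite. Interpolation gives $C_r|\var_j|_{r-1/2}\leq\frac12a_j+C'_r\ve_j$. Also $\ve_j\leq C_r2^{-j}\min(1,\Sigma_j)$. Hence
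\[
a_{j+1}\leq\tfrac12a_j+C_r2^{-j}\Sigma_j,
\]
and so
\[
\Sigma_{j+1}+a_{j+1}=\Sigma_j+2a_{j+1}\leq(1+2C_r2^{-j})(\Sigma_j+a_j).
\]
The product of these factors converges. Therefore $\sum a_j\leq C_r|A|_r$ and $|v|_{r+1/2}\leq C_r|A|_r$. The estimate for $F-\mathrm{id}$ follows, since $E(z,0)=z$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{local}]
We follow the dilation argument of \cite{GG}. In suitable linear coordinates, $p=0$ and $H$ is defined by $A$ with $A(0)=0$. By formal integrability the linear part of $A$ is $\db$-closed, so it equals $-\db f$ for a homogeneous quadratic polynomial map $f$. In the coordinates $z+f(z)$ we have $A(0)=0$ and $\nabla A(0)=0$. The Levi form at $0$ is then the standard one. After a holomorphic quadratic change of coordinates, the given side is $y_n\geq|z'|^2+R(z',x_n)$, where $R_\ve=\ve^{-2}R(\ve z',\ve^2x_n)\to0$ in $C^2$ on compact sets as $\ve\to0$.

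Pull back by $(z',z_n)\mapsto(\ve z',\ve^2z_n)$. The new coefficients are $\ve^kA^\beta_{\bar\alpha}(\ve z',\ve^2z_n)$ with $k\geq-1$, so they tend to $0$ in $C^1$ on bounded sets. Let $\lambda$ be a smooth convex function that vanishes on $[0,1]$ and is positive on $(1,\infty)$. The domains
\[
\{-y_n+|z'|^2+R_\ve+\lambda(|z|^2)<0\},
\]
taken inside a fixed large ball, lie in the dilated side and coincide with its interior near $0$. They converge in $C^2$ to a bounded convex strongly pseudoconvex domain. By the stability of $\delta$, Theorem~\ref{main} applies to them for small $\ve$.
\end{proof}

\section{Sharpness}\label{s:ex}

\subsection{The gain of regularity}
We adapt Stein's example for the $\db$ equation; see \cite{Ke}, and \cite{Go2} for a version for connections.

\begin{proof}[Proof of Theorem~\ref{sharp}(a)]
Let $h(z_1)=\ve(1-z_1)^{r+i}$ and $A=-h\,d\bar z_2\otimes\pd/\pd z_2$. The fields $X_\alpha$ commute, since $h$ is holomorphic in $z_1$. The bounds $|\nabla^lh|\leq C_l\ve|1-z_1|^{r-l}$ show that $A$ is $O(\ve)$ in $\Lip\cap\La^r$.

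Suppose that $F\in\La^s(\mathbb B)$ is an embedding with $F_*H=T^{0,1}$. We may assume that $s>r+1/2$ is not an integer. Each component $f$ of $F$ satisfies $f_{\bar z_2}=hf_{z_2}$. As $h(1)=0$ and $F$ is an immersion, some component has $f_{z_2}(1,0,\dots,0)\neq0$.

Fix a small $\tau_0$, and let $0<\tau<\tau_0/2$. For $x\in I=[1-\tau_0,1-\tau]$, the disc $\{(x,z_2,0)\colon|z_2|\leq\sqrt\tau\}$ lies in $\mathbb B$. Let $a(x)$ and $b(x)$ be the averages of $f_{\bar z_2}$ and $f_{z_2}$ over this disc. Then $a=hb$, both are bounded, and $|b|\geq c>0$. By Stokes' theorem,
\[
a=\frac1{2\pi i\tau}\oint f\,dz_2,\qquad b=-\frac1{2\pi i\tau}\oint f\,d\bar z_2,
\]
so their $C^s(I)$ norms are $O(\tau^{-1/2})$. Hence $\|h\|_{C^s(I)}=\|a/b\|_{C^s(I)}\leq C\tau^{-1/2}$. Comparing the derivatives of $h$ of order $\lfloor s\rfloor$ at $1-\tau$ and $1-2\tau$ gives $\|h\|_{C^s(I)}\geq c\tau^{r-s}$. This is a contradiction as $\tau\to0$.
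\end{proof}

\subsection{The smallness condition}
We first create a concave boundary point and then twist the structure near it. Hill \cite{Hi} found that integrability up to the boundary can fail at points with one negative Levi eigenvalue. The gluing below is in the spirit of the nonfillable structures of Rossi \cite{Ro} and Andreotti--Siu \cite{AS}.

Write $z=(x,y,z'')\in\C\times\C\times\C^{n-2}$.

\begin{lemma}\label{twist}
Let $W\Subset\{(x,y)\neq(0,0)\}$ be a domain that contains, for some $a,b>0$, the sets
\[
\Delta_1=\{x=-a,\ |y|\leq b,\ z''=0\},\qquad\Delta_2=\{|x|\leq a,\ |y|=b,\ z''=0\}.
\]
There are smooth complex structures $H_\ve$ near $\ov W$, tending to the standard one in $C^\infty$ as $\ve\to0$, such that for small $\ve>0$ no holomorphic map $(W,H_\ve)\to\C^n$ is injective.
\end{lemma}
\begin{proof}
Let
\[
u_1=\frac{\bar y}{x(|x|^2+|y|^2)},\qquad u_2=\frac{\bar x}{y(|x|^2+|y|^2)},
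\]
so that $u_1+u_2=1/(xy)$. On $\{x\neq0\}$ and on $\{y\neq0\}$, respectively, put
\[
\Phi_1=(xe^{\ve u_1},ye^{-\ve u_1},z''),\qquad\Phi_2=(xe^{-\ve u_2},ye^{\ve u_2},z'').
\]
These maps tend to the identity in $C^\infty$ on compact sets. Moreover $\Phi_2=\Upsilon\circ\Phi_1$, where
\[
\Upsilon(x,y,z'')=(xe^{-\ve/(xy)},ye^{\ve/(xy)},z'')
\]
is biholomorphic on $\{xy\neq0\}$. So the pull-backs of the standard structure by $\Phi_1$ and $\Phi_2$ agree, and they define $H_\ve$.

Let $f$ be $H_\ve$-holomorphic on $W$, and restrict it to $z''=0$. For small $\ve$, the function $f_k=f\circ\Phi_k^{-1}$ is holomorphic on a fixed neighborhood of $\Delta_k$. Also $f_1=f_2\circ\Upsilon$ near $\Delta_1\cap\Delta_2$, and $f_2\circ\Upsilon$ is holomorphic near the torus $\{|x|=a,\ |y|=b\}$. Its Laurent coefficients of negative order in $y$ vanish for $x$ near $-a$, hence identically.

Grouping the Laurent series of $f_2$, write
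\[
f_2=\sum_{l\in\mathbb Z}y^l\alpha_l(xy),\qquad f_2\circ\Upsilon=\sum_{l\in\mathbb Z}y^le^{l\ve/(xy)}\alpha_l(xy),
\]
where $\alpha_l(c)$ is holomorphic near $\{|c|\leq ab\}$. No negative power of $y$ occurs in the second series, so $e^{l\ve/c}\alpha_l(c)$ has at most a pole at $c=0$. For $l\neq0$ this forces $\alpha_l=0$. Since $\Phi_2$ preserves $xy$, every $f$ is a function of $xy$ on a neighborhood of $\Delta_2$ in $\{z''=0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{sharp}(b) and (c)]
After a translation the domain is
\[
M=\{|x+1|^2+|y|^{2\nu}+|z''|^2<1\},
\]
with $\nu=1$ in (b) and $\nu=2$ in (c). Let $g_0=|y|^2\chi(z)$, where $\chi\in C_0^\infty(\C^n)$ is real and equals $1$ near $0$. For large $k$ put
\[
g=\frac1k\sum_{j=1}^k4^{-j}g_0(2^jz)\quad\text{in (b)},\qquad g=\frac1kg_0\quad\text{in (c)}.
\]
As $k\to\infty$, $g\to0$ in $\La^2$ in case (b), by \eqref{P2}, and in $C^\infty$ in case (c). In both cases $g$ vanishes on $\{y=0\}$, and $g=\lambda|y|^2$ near $0$, with $\lambda=1$ and $\lambda=1/k$ respectively.

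Fix $k$, let $b$ be small, and put $a=\lambda b^2/8$. The map $G(z)=(x+g(z)-a/2,y,z'')$ is a diffeomorphism of $\C^n$. Let $W=G(M)$. At points of $\ov W$ with $y=0$ we have $\operatorname{Re}x\leq-a/2$, so $\ov W$ avoids $\{x=y=0\}$. A point $(x,y,0)$ of $\Delta_1\cup\Delta_2$ equals $G(x',y,0)$ with $x'=x-\lambda|y|^2+a/2$. In both cases, and on both sets,
\[
2\operatorname{Re}x'+|x'|^2+|y|^{2\nu}\leq-a+O(b^4)<0.
\]
Thus $W$ satisfies the hypotheses of Lemma~\ref{twist}, and $(M,G^*H_\ve)$ admits no holomorphic embedding into $\C^n$.

As $\ve\to0$, the form $A$ of $G^*H_\ve$ converges in $C^\infty(\ov M)$ to the form $A_0$ of the pull-back by $G$ of the standard structure. This $A_0$ is a smooth function of $\nabla g$ that vanishes when $\nabla g=0$, so $|A_0|_s\leq C_s|g|_{s+1}$ for $s>0$. Taking $k$ large and then $\ve$ small makes $A$ as small as we please, in $\La^1$ in case (b) and in $C^\infty$ in case (c).
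\end{proof}

\end{document}
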